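# Specialization of Higher Chow Cycles in One-Parameter Families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on a smooth projective family over a complex curve, finitely many elements of $\mathrm{CH}^p(X,m)$, $m\ge2$, with independent cycle classes stay independent on all but finitely many fibers. No condition is imposed on the number of cycles, on the monodromy, or on the degree of the parameter. The case $p=m=2$ is a specialization theorem for $K_2$ of curves. For symbols on nonproper fibers, where finiteness fails, we prove that the exceptional parameters have bounded height. This extends a theorem of Bombieri, Masser and Zannier from units to symbols of any length. We apply the results to Eisenstein symbols.

## Introduction

Let $\pi:X\to S$ be a smooth projective morphism onto a smooth connected affine complex curve. If $X$ is an abelian scheme without fixed part, defined over $\overline{\mathbb Q}$, J. Silverman [27] showed that independent sections become dependent only over a set of bounded height. E. Bombieri, D. Masser and U. Zannier [9] proved the analogue for units on $S$. These sets are infinite in general, and finiteness requires further conditions which make a relation unlikely, see [2], [24]. For cycles of higher codimension, see [19].

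Sections and units belong to Bloch's higher Chow groups $\mathrm{CH}^p(X,m)$ [5] with $m=0$ and $m=1$ respectively. For $m\ge2$ the specialization problem is the following.

(0.1) Suppose that $\xi_1,\dots,\xi_r\in\mathrm{CH}^p(X,m)$ have linearly independent classes in $H^{2p-m}(X,\mathbb Q)$. Are their restrictions to $X_s$ linearly independent for all but finitely many $s\in S$?

An affirmative answer is suggested by the Zilber–Pink conjecture for variations of mixed Hodge structure [22]. To our knowledge the question has been open even for $K_2$ of elliptic curves. Explicit elements of $K_2$ have been tested numerically on individual fibers [15], and proved independent near a degenerate fiber [23]. Such arguments use the real regulator at one embedding, which has a real kernel at every $s$ as soon as $r$ exceeds the dimension of its target. The open image theorem of A. Cadoret and A. Tamagawa [12] allows any $r$, but it concerns only points of bounded degree.

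In this paper we answer (0.1) in a slightly stronger form. Let $cl(\xi)\in H^{2p-m}(X,\mathbb Q(p))$ be the cycle class of $\xi$, and $\xi_s$ its restriction to $X_s$.

**0.2. Theorem.** *Assume $m\ge2$, and let $\Lambda$ be a finite-dimensional subspace of $\mathrm{CH}^p(X,m)_{\mathbb Q}$. There is a finite set $\Sigma\subset S(\mathbb C)$ with the following property. If $\xi\in\Lambda$ and $\xi_s=0$ for some $s\notin\Sigma$, then $cl(\xi)=0$, and the regulator of $\xi$ vanishes on every fiber. In particular, the answer to* (0.1) *is yes.*

The assertion is false for $m=0,1$, see (3.4). The main step is a uniform bound for the zeros of the real regulator (see (2.1) for the definition):

**0.3. Theorem.** *With the above notation, there is an integer $M$ such that, for every $\xi\in\Lambda\otimes\mathbb R$ with $cl(\xi)\ne0$, the real regulator of $\xi$ vanishes at no more than $M$ points of $S$.*

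A relation between cycles is preserved by automorphisms of $\mathbb C$. Hence (0.3) bounds the degree of every exceptional parameter, and [12] can then be applied. Bounding a degree by real equations which hold at all conjugates is a known device for torsion points of tori, see [13]. The proof of (0.3) combines the use of Griffiths transversality familiar from Beilinson's rigidity theorem [3] with o-minimality. For zero loci of a single normal function, and for o-minimality in mixed Hodge theory, see [11] and [1].

If the fibers are not proper, the exceptional set can be infinite. For symbols we can still bound its height:

**0.4. Theorem.** *Let $S$ be a smooth connected curve over $\overline{\mathbb Q}$, and $\pi:U\to S$ a smooth morphism with irreducible fibers of dimension $d\ge0$. Let $\xi_1,\dots,\xi_r$ be linear combinations of symbols $\{f_0,\dots,f_d\}$ of units on $U$. Assume that the corresponding forms $d\log\xi_j\in\Gamma(U,\Omega^{d+1})$ are linearly independent over $\mathbb Q$. Then the points $s\in S(\overline{\mathbb Q})$ for which the $\xi_j$ become dependent in $\mathrm{CH}^{d+1}(U_s,d+1)_{\mathbb Q}$ have bounded height.*

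For $d=0$ this is the theorem of [9]. For $d=1$ the group is a subspace of $K_2(\overline{\mathbb Q}(U_s))_{\mathbb Q}$. The proof computes a regulator near a degenerate fiber, as in [23], but at every place and uniformly in the linear combination. Local terms of this kind also occur in K. Kato's heights of mixed motives [21].

We do not prove the Hodge-theoretic form of (0.1), in which one only assumes a relation between regulators at a single embedding. Nor do we treat bases of higher dimension.

Sect. 1 recalls the Hodge and $\ell$-adic normal functions of a higher cycle. Theorems (0.3), (0.2) and (0.4) are proved in Sects. 2, 3 and 4 respectively, and Sect. 5 contains examples.

Varieties are quasi-projective. The cohomology of a complex variety is that of the associated analytic space.

## 1. Normal functions of higher cycles

**1.1. Cycle classes.** In Sects. 1–3 we fix $p$ and $m\ge2$, and put
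$$i=2p-m-1,\qquad V=R^i\pi_*\mathbb Q(p).$$
Thus $V$ is a polarizable variation of Hodge structure of weight $-m-1\le-3$. Since $S$ is affine, the Leray spectral sequence gives
$$0\to H^1(S,V)\to H^{i+1}(X,\mathbb Q(p))\to H^0(S,R^{i+1}\pi_*\mathbb Q(p))\to0 .$$
The class $cl(\xi)$ is a Hodge class, that is, a morphism of mixed Hodge structures from $\mathbb Q$. The last term is pure of weight $-m\neq0$. Therefore $cl(\xi)\in H^1(S,V)$.

**1.2. Hodge realization.** The cycle map assigns to $\xi$ a morphism $\mathbb Q_X\to\mathbb Q_X(p)[i+1]$ in the derived category of mixed Hodge Modules, compatibly with pull-back, see [26, 2.4 and 2.6]. There is no nonzero morphism $\mathbb Q_S\to R^{i+1}\pi_*\mathbb Q(p)$. Hence adjunction and the Leray spectral sequence give an extension $\nu(\xi)$ of $\mathbb Q_S$ by $V$. It is an admissible variation of mixed Hodge structure by [25, 3.27].

The class $\nu(\xi)$ is linear in $\xi$. Its underlying extension of local systems has class $cl(\xi)$. Its fiber at $s$ is the regulator of $\xi_s$ in $\mathrm{Ext}^1_{\rm MHS}(\mathbb Q,V_s)$. Taking a basis of $\Lambda$, we get an extension of admissible variations
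$$0\to V\to E\to\Lambda\otimes\mathbb Q_S\to0,\tag{1.2.1}$$
whose pull-back by each $\xi\in\Lambda$ is $\nu(\xi)$.

By [14, 4.1.2 and 4.2.6] there is a decomposition of variations $V=V^0\oplus V'$, where $V^0$ is constant and $V'$ is a semisimple local system without trivial constituents.

**1.3. Lemma.** *Let $\xi\in\mathrm{CH}^p(X,m)_{\mathbb Q}$.*

(i) *The class $cl(\xi)$ belongs to $H^1(S,V')$.*

(ii) *If $cl(\xi)=0$ and $\nu(\xi)$ splits at one point, then $\nu(\xi)=0$.*

*Proof.* The weights of $H^1(S,V^0)=H^1(S,\mathbb Q)\otimes V^0_s$ are at most $2-m-1<0$. So it contains no nonzero Hodge class, and (i) follows.

If $cl(\xi)=0$, the global flat sections of $\nu(\xi)$ form an extension of $\mathbb Q$ by $H^0(S,V)=V_s^0$. By the theorem of the fixed part [28], this is a constant extension of mixed Hodge structures, and $\nu(\xi)$ is its push-out to $V$. It is therefore the $V^0$-component of every fiber of $\nu(\xi)$. This gives (ii). ∎

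**1.4. $\ell$-adic realization.** Let $k\subset\mathbb C$ be a finitely generated field over which $\pi$ and a basis of $\Lambda$ are defined. Write $S_k$ for the model of $S$, and fix a prime $\ell$. We have a cycle map to continuous étale cohomology, compatible with pull-back and with the Betti cycle class, see [6], [20].

By (1.1) the class of $\xi$ vanishes on the geometric fibers. So the Leray spectral sequence gives an element of $H^1(\pi_1(S_k),V_\ell)$, where $V_\ell$ is a stalk of $V\otimes\mathbb Q_\ell$. The decomposition $V_\ell=V_\ell^0\oplus V'_\ell$ is stable under $\pi_1(S_k)$, because the geometric fundamental group $\pi_1(S_{\bar k})$ is a normal subgroup. Projecting to $V'_\ell$, we obtain an extension of continuous representations of $\pi_1(S_k)$
$$0\to V'_\ell\to E_\ell\to\Lambda\otimes\mathbb Q_\ell\to0 .\tag{1.4.1}$$
It has the following two properties.

(1.4.2) The pull-back of (1.4.1) by $\xi\in\Lambda$, restricted to $\pi_1(S_{\bar k})$, has class $cl(\xi)\in H^1(S,V')\otimes\mathbb Q_\ell$. Here we use (1.3)(i).

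(1.4.3) Let $K/k$ be finitely generated and $s\in S_k(K)$. If $\xi_s=0$ over $K$, then $\xi$ has a lift to $E_\ell$ which is fixed by $\mathrm{Gal}(\bar K/K)$, acting through $s$.

## 2. Zeros of the real regulator

**2.1. Definition.** For $\xi\in\Lambda_{\mathbb R}:=\Lambda\otimes\mathbb R$, let $Z(\xi)$ be the set of $s\in S(\mathbb C)$ such that $\xi$ has a lift
$$e\in E_{s,\mathbb R}\cap F^0E_{s,\mathbb C}.$$
This is the zero set of the real regulator of $\xi$, which takes values in $V_{s,\mathbb C}/(F^0+V_{s,\mathbb R})$. The lift is unique, because $V_{s,\mathbb R}\cap F^0=0$ in negative weight. If $\xi\in\Lambda$ and $\xi_s=0$, then $s\in Z(\xi)$.

**2.2. Lemma.** *Trivialize the local system $E$ over a simply connected open subset of $S$. Let $u\mapsto(s(u),e(u))$ be a $C^1$ path such that $e(u)$ is a real lift of $\xi$ in $F^0E_{s(u)}$. If $s(u)$ is not constant, then $cl(\xi)=0$.*

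*Proof.* The derivative $e'(u)$ is real. It lies in $V$, since the image of $e(u)$ in $\Lambda_{\mathbb R}$ is constant. Write $e(u)=\sum a_j(u)\varphi_j(s(u))$, where $(\varphi_j)$ is a local holomorphic frame of $F^0$. Differentiating and using Griffiths transversality, we get $e'(u)\in F^{-1}$. Thus
$$e'(u)\in F^{-1}V_{s(u)}\cap\overline{F^{-1}V_{s(u)}} .$$
This intersection is zero because the weight is at most $-3$. So $e(u)$ is a constant $e$.

Extend $e$ to a flat section on the universal covering of $S$. Its image in the holomorphic bundle $E/F^0$ vanishes along a nonconstant path, hence identically. Every translate of $e$ by a covering transformation is again a real lift of $\xi$ in $F^0$, and so it equals $e$ by the uniqueness in (2.1). Therefore $\xi$ lifts to a global flat section of $E_{\mathbb R}$, and $cl(\xi)=0$ in $H^1(S,V_{\mathbb R})$. ∎

**2.3. Proof of Theorem (0.3).** Pull-back by a connected finite étale covering of $S$ is injective on $H^1(S,V_{\mathbb R})$, and replaces $Z(\xi)$ by its inverse image. We may thus assume that the local monodromies of $V$ at infinity are unipotent. Then so are those of $E$.

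Near a point at infinity take a coordinate $t=\exp(2\pi\sqrt{-1}\,z)$, and let $N$ be the logarithm of the monodromy. By admissibility, $F^0$ extends to a subbundle of the canonical extension. In a flat real frame we therefore have
$$F^0_z=\exp(zN)\,\Psi(t),$$
where $\Psi$ is a holomorphic map from a neighborhood of $t=0$ to a Grassmannian. The matrix $\exp(zN)$ is polynomial in $z$. So for $a$ large, $z\mapsto F^0_z$ is definable in $\mathbb R_{\rm an,exp}$ on the strip $0\le\mathrm{Re}\,z\le1$, $\mathrm{Im}\,z\ge a$. This structure is o-minimal [17].

The rest of $S$ is covered by finitely many closed coordinate disks, on which $F^0$ is a restricted analytic map. Let $B$ be one of these finitely many strips and disks. Then
$$W=\{(\xi,s,e)\in\Lambda_{\mathbb R}\times B\times E_{\mathbb R}\ :\ e\in F^0_s,\ e\mapsto\xi\}$$
is definable. Its fiber $W_\xi$ projects bijectively onto the set of points of $B$ lying over $Z(\xi)$.

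If $W_\xi$ is infinite, it contains an injective $C^1$ path by cell decomposition [16, Ch. 7]. The projection of this path to $B$ is not constant, so $cl(\xi)=0$ by (2.2). Thus $W_\xi$ is finite whenever $cl(\xi)\neq0$. The finite fibers of a definable family have uniformly bounded cardinality [16, Ch. 3]. Adding these bounds over all $B$ gives $M$. ∎

**2.4. Corollary.** *Let $k$ be as in* (1.4). *If $\xi\in\Lambda$, $cl(\xi)\ne0$, and $\xi_s=0$ for some $s\in S(\mathbb C)$, then $s$ is algebraic over $k$ of degree at most $M$.*

*Proof.* An automorphism $\sigma$ of $\mathbb C$ over $k$ induces an isomorphism
$$\mathrm{CH}^p(X_s,m)_{\mathbb Q}\simeq\mathrm{CH}^p(X_{\sigma s},m)_{\mathbb Q}$$
sending $\xi_s$ to $\xi_{\sigma s}$. So the orbit of $s$ under $\mathrm{Aut}(\mathbb C/k)$ lies in $Z(\xi)$, and has at most $M$ elements. The orbit of a transcendental point is infinite, and that of an algebraic point has $[k(s):k]$ elements. ∎

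## 3. Proof of the specialization theorem

We use the following result [12, Thm. 1.1].

**3.1. Theorem** (Cadoret–Tamagawa). *Let $S_k$ be a smooth geometrically connected curve over a field $k$ finitely generated over $\mathbb Q$. Let $G$ be the image of a continuous representation $\pi_1(S_k)\to GL_n(\mathbb Z_\ell)$. Assume that the Lie algebra $\mathfrak g$ of the image of $\pi_1(S_{\bar k})$ satisfies $[\mathfrak g,\mathfrak g]=\mathfrak g$. Then, for each $M$, there are only finitely many closed points $s$ of degree at most $M$ such that the image $G_s$ of $\mathrm{Gal}(\bar k/k(s))$ is not open in $G$.*

Let $H$ be the Zariski closure of the monodromy group of $V$. Its identity component is semisimple [14, 4.2.9].

**3.2. Lemma.** *If $H$ is connected, the representation $E_\ell$ satisfies the hypothesis of* (3.1).

*Proof.* The representation preserves a lattice by compactness. The action on $V'_\ell$ gives an exact sequence of Lie algebras
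$$0\to\mathfrak u\to\mathfrak g\to\mathfrak h\to0,\qquad \mathfrak u\subset\mathrm{Hom}(\Lambda\otimes\mathbb Q_\ell,V'_\ell).$$
Since $H$ is connected, every open subgroup of the geometric monodromy group of $V'_\ell$ is Zariski dense in $H_{\mathbb Q_\ell}$. So the algebraic hull of $\mathfrak h$ is $\mathrm{Lie}\,H_{\mathbb Q_\ell}$. A Lie algebra and its algebraic hull have the same derived algebra [10, 7.9]. As $H$ is semisimple, it follows that $\mathfrak h=[\mathfrak h,\mathfrak h]=\mathrm{Lie}\,H_{\mathbb Q_\ell}$.

The ideal $\mathfrak u$ is an $\mathfrak h$-submodule of a sum of copies of $V'_\ell$. Hence it is semisimple without trivial constituents, and $[\mathfrak g,\mathfrak u]=\mathfrak u$. Thus $[\mathfrak g,\mathfrak g]$ contains $\mathfrak u$ and surjects onto $\mathfrak h$. ∎

**3.3. Proof of Theorem (0.2).** By (1.3)(ii) it is enough to prove the assertion about $cl(\xi)$. This assertion descends from a connected finite étale covering of $S$, so we may assume $H$ connected. Choose $k$ and $E_\ell$ as in (1.4), and $M$ as in (0.3). Let $\Sigma$ be the set of complex points lying over the closed points $s$ of $S_k$ of degree at most $M$ for which $G_s$ is not open in $G$. It is finite by (3.1) and (3.2).

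Suppose that $\xi\in\Lambda$, $\xi_s=0$, $s\notin\Sigma$, and $cl(\xi)\neq0$. By (2.4), $s$ lies over a closed point of degree at most $M$. So $G_s$ is open in $G$.

Higher Chow groups commute with filtered unions of base fields. Hence $\xi_s$ already vanishes over a finitely generated extension $K$ of $k(s)$. The image of $\mathrm{Gal}(\bar K/K)$ in $\mathrm{Gal}(\bar k/k(s))$ is open. By (1.4.3), $\xi$ therefore has a lift to $E_\ell$ fixed by an open subgroup of $G$.

This lift is fixed by a subgroup of finite index of $\pi_1(S_{\bar k})$. Averaging over its finite orbit gives a lift fixed by all of $\pi_1(S_{\bar k})$. Then $cl(\xi)=0$ by (1.4.2), a contradiction. ∎

**3.4. Remarks.** (i) The condition $m\ge2$ is optimal. For $m=1$ take $X=S$ and a nonconstant unit. Its class is nonzero, and its value is a root of unity at infinitely many points. For $m=0$ take the difference between a section of infinite order and the zero section of a nonisotrivial elliptic surface.

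(ii) Since $K_m(X)_{\mathbb Q}=\bigoplus_p\mathrm{CH}^p(X,m)_{\mathbb Q}$ by [5], the theorem also holds for finitely generated subgroups of $K_m(X)$, $m\ge2$, with the Chern character in place of $cl$.

## 4. Symbols and heights

**4.1. Corners.** We use the notation of (0.4). Let $f_1,\dots,f_N$ be the units occurring in the $\xi_j$. An element $\xi=\sum a_Ie_I$ of $\bigwedge^{d+1}\mathbb Q^N$ defines a symbol $\sum a_I\{f_I\}$, with restriction $\xi_s$ to $U_s$, and a form
$$\omega(\xi)=\sum_Ia_I\bigwedge_{j\in I}d\log f_j .$$
We also regard $\xi$ as an alternating $(d+1)$-linear form on $\mathbb R^N$. Lift the $\xi_j$ to $\bigwedge^{d+1}\mathbb Q^N$, and let $\Lambda$ now denote the span of the lifts. By hypothesis $\omega$ is injective on $\Lambda$.

Choose a smooth projective $Y\supset U$ such that $D=Y\setminus U$ has simple normal crossings and $\pi$ extends to $Y\to\bar S$. A *corner* is a point lying on $d+1$ components of $D$. Remove the images of the corners from $S$, and blow up in the removed fibers to restore normal crossings. We may then assume that the fiber through every corner is contained in $D$.

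At a corner $P$, let $z_0,\dots,z_d$ be local equations of the components. Let $\mu_a\in\mathbb Z^N$ be the vector of orders of $f_1,\dots,f_N$ along $z_a=0$. Then
$$\rho_P(\xi):=\xi(\mu_0,\dots,\mu_d)$$
is the iterated residue of $\omega(\xi)$ at $P$.

**4.2. Lemma.** *The function $\|\xi\|=\max_P|\rho_P(\xi)|$ is a norm on $\Lambda_{\mathbb R}$.*

*Proof.* The $\rho_P$ are rational linear forms, so it suffices to show that their common kernel in $\Lambda$ is zero. Embed $\overline{\mathbb Q}$ in $\mathbb C$. The class of $(2\pi\sqrt{-1})^{-d-1}\omega(\xi)$ in $H^{d+1}(U,\mathbb C)$ is rational and lies in $F^{d+1}$. If all $\rho_P(\xi)$ vanish, it lies in $W_{2d+1}$. But
$$F^{d+1}\cap\overline{F^{d+1}}\cap W_{2d+1}=0 .$$
Logarithmic forms inject into cohomology [14, 3.2.13–14]. So $\omega(\xi)=0$, and $\xi=0$. ∎

**4.3. Local heights.** Fix a corner $P$, put $c=\pi(P)$, and let $\tau$ be a local parameter of $\bar S$ at $c$. Near $P$ the function $\tau\circ\pi$ is a unit times a monomial $z^n=z_0^{n_0}\cdots z_d^{n_d}$. We may assume $n_0>0$. On an étale neighborhood of $P$ we can absorb an $n_0$-th root of the unit into $z_0$, and write
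$$\tau\circ\pi=z^n,\qquad f_j=c_j\,z_0^{\mu_{0j}}\cdots z_d^{\mu_{dj}}\,u_j,\qquad u_j(P)=1,\tag{4.3.1}$$
with nonzero constants $c_j$. Let $k$ be a number field over which all these data are defined.

For each place $v$ of $k$ there is $0<r_v\le1$ such that the following holds over every complete algebraically closed extension of $k_v$.

- The coordinates $z$ identify a neighborhood $B_v$ of $P$ with the polydisk $|z_a|<r_v$, and $D\cap B_v$ with the union of the coordinate hyperplanes.
- The $u_j$ are analytic on $B_v$, and $|u_j-1|<1$ there.
- The set $\pi(B_v)$ lies in a neighborhood $\Delta'_v$ of $c$ which $\tau$ maps isomorphically onto a disk of radius at least $r_v$.

This follows from the inverse function theorem. By Hensel's lemma on smooth integral models, we may take $r_v=1$ for almost all $v$, with $\Delta_v'$ the residue disk of $c$.

Put $|n|=\sum n_a$. Let $\varepsilon_v=r_v^{|n|}$ for finite $v$, and $\varepsilon_v=(r_v/2)^{|n|}$ for infinite $v$. Let $\Delta_v\subset\Delta'_v$ be defined by $|\tau|<\varepsilon_v$. For $s\in S(\overline{\mathbb Q})$ and an extension $w$ of $v$ to $\overline{\mathbb Q}$, put
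$$\lambda_w(s)=-\log|\tau(s)|_w\ \text{ if } s\in\Delta_v,\qquad\lambda_w(s)=0\ \text{ otherwise.}$$
These are local heights for the divisor $c$, up to bounded terms at finitely many $v$.

By Riemann–Roch there is a function $t_P\in k(S)$ whose only zero is $c$, say of order $b$. The comparison of local heights [8, Ch. 2] gives constants $C'_v\geq 0$, zero for almost all $v$, such that
$$\log^+|1/t_P(s)|_w\le b\,\lambda_w(s)+C'_v .\tag{4.3.2}$$

**4.4. Proposition.** *There are constants $C_v\ge0$, zero for almost all $v$, such that*
$$|\rho_P(\xi)|\,\lambda_w(s)\le C_v\|\xi\|$$
*for all $w\mid v$, whenever $\xi\in\Lambda$, $s\in S(\overline{\mathbb Q})$ and $\xi_s=0$.*

*Proof.* We may assume $s\in\Delta_v$. Write $\lambda=\lambda_w(s)$.

*Finite places.* Let $q$ be the residue characteristic. We normalize $w$ so that $\log|\overline{\mathbb Q}^*|_w=\mathbb Q\log q$. Since $\lambda>-|n|\log r_v$, we can choose real numbers $x_a>-\log r_v$ with $\sum n_ax_a=\lambda$, such that $\log q,x_1,\dots,x_d$ are linearly independent over $\mathbb Q$.

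Let $\Omega$ be a complete algebraically closed extension of $(\overline{\mathbb Q},w)$ with $|\Omega^*|=\mathbb R_{>0}$. Choose $z_1,\dots,z_d\in\Omega$ with $-\log|z_a|=x_a$, and solve $z^n=\tau(s)$ for $z_0$. Then $-\log|z_0|=x_0$, and we get a point of $B_v$. Its image $y\in U(\Omega)$ lies over $s$, because $\tau$ is injective on $\Delta'_v$.

The elements $z_1,\dots,z_d$ are algebraically independent over $\overline{\mathbb Q}$, as their values are independent modulo $\mathbb Q\log q$. They are algebraic over $\overline{\mathbb Q}(y)$. So $y$ is a generic point of $U_s$, and $\mathrm{val}(g)=-\log|g(y)|$ is a valuation of $\overline{\mathbb Q}(U_s)$.

For $g\ne0,1$, either one of $\mathrm{val}(g)$, $\mathrm{val}(1-g)$ is zero, or they are equal. Hence
$$\{g_0,\dots,g_d\}\mapsto\mathrm{val}(g_0)\wedge\dots\wedge\mathrm{val}(g_d)\in\textstyle\bigwedge^{d+1}_{\mathbb Q}\mathbb R$$
is well defined on the Milnor group $K^M_{d+1}(\overline{\mathbb Q}(U_s))$. This group is the higher Chow group $\mathrm{CH}^{d+1}(\,\cdot\,,d+1)$ of the generic point, by the theorem of Nesterenko–Suslin and Totaro [29]. So the map kills $\xi_s$.

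Put $\gamma=(-\log|c_j|_w)_j$ and $\mu'_a=\mu_a-(n_a/n_0)\mu_0$. By (4.3.1),
$$(\mathrm{val}(f_j))_j=\gamma+(\lambda/n_0)\,\mu_0+\sum_{a\ge1}x_a\mu'_a .$$
The entries of $\gamma+(\lambda/n_0)\mu_0$ lie in $\mathbb Q\log q$. Taking the coefficient of $\log q\wedge x_1\wedge\dots\wedge x_d$, we get $\xi(\gamma+(\lambda/n_0)\mu_0,\mu'_1,\dots,\mu'_d)=0$. That is,
$$\rho_P(\xi)\,\lambda=-n_0\,\xi(\gamma,\mu'_1,\dots,\mu'_d).$$
The right side is a linear form in $\xi$ depending only on $v$, and it is zero for almost all $v$. The estimate follows.

*Infinite places.* Embed $\overline{\mathbb Q}$ in $\mathbb C$ according to $w$. Only finitely many complex families arise, since the data are defined over $k$. The class of the symbol in real Deligne cohomology is represented by $\omega(\xi)$ together with a real $C^\infty$ $d$-form $\eta(\xi)$ on $U$ such that
$$d\eta(\xi)=\mathrm{Re}\big((\sqrt{-1})^{-d}\omega(\xi)\big),$$
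see [3], [18]. We choose $\eta(\xi)$ linear in $\xi$. Its restriction to $U_s$ is closed and represents the real regulator of $\xi_s$. So this restriction is exact.

For $0<|\tau|\le\varepsilon_v$ consider the compact $d$-cycle
$$T_\tau=\{z^n=\tau,\ |z_1|=\dots=|z_d|=r_v/2\}\subset B_v ,$$
and put $\Phi(\tau)=\int_{T_\tau}\eta(\xi)$. Then $\Phi(\tau(s))=0$. On $B_v$ we have
$$\omega(\xi)=(\rho_P(\xi)+g(z))\,\frac1{n_0}\frac{d\tau}\tau\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d},$$
where $g=\sum_{\alpha\ne0}g_\alpha z^\alpha$ is holomorphic and linear in $\xi$.

The cycle $T_\tau$ is a coset of the compact group $\{|z_a|=1,\ z^n=1\}$, and covers the torus in $z_1,\dots,z_d$ with degree $n_0$. A monomial $z^\alpha$ has nonzero mean on it only if $\alpha$ is an integer multiple of $n$. So the mean of $g$ on $T_\tau$ is $g^*(\tau)=\sum_{l\ge1}g_{ln}\tau^l$.

Let $\tau_0$ be the point of modulus $\varepsilon_v$ on the ray through $\tau$. Stokes' theorem gives
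$$\Phi(\tau)-\Phi(\tau_0)=\pm(2\pi)^d\Big(\rho_P(\xi)\log|\tau/\tau_0|+\mathrm{Re}\int_{\tau_0}^\tau g^*(u)\frac{du}u\Big).$$
Both $\Phi(\tau_0)$ and $g^*(u)/u$ are $O(\|\xi\|)$, uniformly for $|\tau_0|=\varepsilon_v$ and $|u|\le\varepsilon_v$. Setting $\tau=\tau(s)$ gives the estimate. ∎

**4.5. Proof of Theorem (0.4).** Suppose $\xi_s=0$ with $0\ne\xi\in\Lambda$. Choose a corner $P$ with $|\rho_P(\xi)|=\|\xi\|$, which is nonzero by (4.2). By (4.4) we have $\lambda_w(s)\le C_v$ for all $v$ and all $w\mid v$. By (4.3.2) the height of $t_P(s)$ is then bounded by a constant depending only on $P$. There are finitely many corners, and each $t_P$ is nonconstant. So the height of $s$ is bounded. ∎

**4.6. Remarks.** (i) The set in (0.4) need not be finite. If $a$ is a nonconstant unit on $S$, the symbol $\{a,f_1,\dots,f_d\}$ is torsion wherever $a(s)$ is a root of unity.

(ii) Let $X\to S$ be projective with connected fibers of dimension $d\ge1$, let $p=m=d+1$, and suppose all data are defined over $\overline{\mathbb Q}$. The cycles become combinations of symbols on a dense open set [29], and their classes are represented by the forms $d\log\xi_j$. In this case (0.1) also follows from (0.4), (2.4) and Northcott's theorem. This second proof does not use (3.1).

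## 5. Examples

**5.1. Eisenstein symbols.** Let $N\ge3$ and $n\ge1$, and let $\mathcal E$ be the universal elliptic curve over the connected modular curve $Y(N)$. Beilinson [4] attached to each divisor of degree zero supported on $\mathcal E[N]$ an element of $\mathrm{CH}^{n+1}(\mathcal E^n,n+1)_{\mathbb Q}$, where $\mathcal E^n$ is the fiber power. Its cycle class is given by an Eisenstein series of weight $n+2$. These elements span a finite-dimensional space, so (0.2) gives:

**5.2. Corollary.** *For given $N$ and $n$, there are only finitely many complex elliptic curves on which the Eisenstein symbols of level $N$ satisfy a rational linear relation that the corresponding Eisenstein series do not satisfy.*

For $n=1$ the exotic relations found numerically by Bloch and Grayson [7] are expected to come from such relations in $K_2$. Here the number of independent classes is the number of cusps. It tends to infinity with $N$, whereas the target of the real regulator on a fiber has dimension $2$.

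**5.3. Plane curves.** Let $L_1,\dots,L_N$, $N\geq3$, be affine linear forms on $\mathbb C^2$ defining lines of which no two are parallel and no three are concurrent. Let $[a,b]$ be the determinant of the linear parts of $L_a,L_b$. Consider the smooth projective curves $L_1\cdots L_N=t$, of genus $g=\binom{N-1}2$, and the $g$ symbols
$$\xi_{ab}=\Big\{\frac{[N,b]}{[a,b]}\frac{L_a}{L_N},\ \frac{[N,a]}{[b,a]}\frac{L_b}{L_N}\Big\}\qquad(1\le a<b<N).$$
These are among the elements of H. Liu and R. de Jeu [23]. Their tame symbols are trivial, so they define elements of $\mathrm{CH}^2(X,2)_{\mathbb Q}$ for the family $X$.

For $a'<b'<N$, the double residue of $d\log\xi_{ab}$ at $L_{a'}=L_{b'}=0$ is $\pm1$ if $(a',b')=(a,b)$, and $0$ otherwise. So the cycle classes are independent. The limit computation of [23] gives the independence of the $\xi_{ab}$ for small $t\neq 0$. By (0.2) they are independent for all but finitely many $t\in\mathbb C$.
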